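\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem*{MThm}{Main Theorem}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PrfOf}[1]{\medskip\noindent\textit{Proof of #1.}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\Ktop}{K^{\rm top}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sfa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}

\begin{document}

\title[The Baum-Connes conjecture and subgroups]{Codescent and the failure of the Baum-Connes conjecture to pass to subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

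\begin{abstract}
The Baum-Connes Conjecture passes neither to subgroups nor to overgroups of index two. In particular, it is strictly weaker than the codescent property of Balmer and Matthey.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}

In \cite{BM}, Balmer and Matthey recast five Isomorphism Conjectures as statements of \emph{codescent}. These are, without twisted coefficients, the conjectures of
\begin{itemize}
\item[\textbf{(1)}] Baum-Connes, over the complex numbers,
\item[\textbf{(2)}] Baum-Connes, over the real numbers,
\item[\textbf{(3)}] Bost,
\item[\textbf{(4)}] Farrell-Jones, for algebraic $K$-theory,
\item[\textbf{(5)}] Farrell-Jones, for $L$-theory.
\end{itemize}
Each of them provides a diagram of spectra $X_G$ on the orbit category of a group $G$. Let $\mathcal D$ consist of the orbits with virtually cyclic stabilizers. By \cite[Thms.~1.1 and~1.2]{BM}, the diagram $X_G$ satisfies $\mathcal D$-codescent at $G/H$ exactly when $H$ satisfies the conjecture. The Main Theorem of \cite{BM} therefore characterizes $\mathcal D$-codescent by the validity of the conjecture for \emph{every subgroup} of $G$. Is its validity for $G$ alone enough? This is the question whether the conjectures pass to subgroups, recorded as open by L\"uck and Reich \cite{LR}. We answer it for (1) and (2).

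With arbitrary coefficients, Conjecture (1) does pass to subgroups \cite{CE}, and it is false \cite{HLS}. Without coefficients it was recently disproved by OpenAI \cite{OA1,OA2}. The counterexample of \cite{OA1}, refined by Yu \cite{Yu}, is a projection of irrational trace. Such a projection survives in every overgroup, so by L\"uck's trace theorem \cite{Lu} these groups never embed in a group satisfying (1). In the other direction, Alekseev and Finn-Sell \cite{AF} prove (1) for certain groups containing expanders. To settle the question we compute the defect of the assembly map
$$
\mu^G_*\colon\quad \Ktop_*(G)\longrightarrow K_*(C^*_rG)
$$
exactly, for groups in which it can be prescribed.

\begin{Thm}\label{realize}
Let $M$ be a finite simplicial complex with a simplicial involution fixing a base vertex $*$. There is a finitely generated group $H$, with an action of $\bbZ/2$, such that for $G=H\rtimes\bbZ/2$ the maps $\mu_*^H$ and $\mu_*^G$ are injective and
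$$
\coker\mu_i^H\cong\widetilde K^i(M)\,,\qquad
\coker\mu_i^G\cong\widetilde K^i_{\bbZ/2}(M)\qquad(i=0,1)\,.
$$
\end{Thm}

\begin{Thm}\label{any}
Any two finitely generated abelian groups occur as $\coker\mu^H_0$ and $\coker\mu^H_1$ for a finitely generated group $H$ whose assembly map is injective.
\end{Thm}

\begin{MThm}
Consider Conjecture {\rm(1)} or {\rm(2)}. Each of the following occurs for some finitely generated group $G$ and some subgroup $H$ of index two\,:
\begin{itemize}
\item[(i)] $G$ satisfies the conjecture and $H$ does not; thus $X_G$ satisfies $\mathcal D$-codescent at $G/G$ but not at $G/H$;
\item[(ii)] $H$ satisfies the conjecture and $G$ does not; thus $X_G$ satisfies $\mathcal D$-codescent at $G/H$ but not at $G/G$.
\end{itemize}
In {\rm(i)}, one can have $\mu_0^H$ injective with cokernel $\bbZ/3$, and $\mu_1^H$ bijective.
\end{MThm}

So the quantifier in the Main Theorem of \cite{BM} cannot be removed. An analogue of (ii) with a fixed non-trivial coefficient algebra, for a prime index, is due to Meyer \cite{Me}.

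\begin{Rem}
We do not settle the question for (3)--(5), where a negative answer would disprove the conjecture itself. Our groups have torsion, and we do not claim that they are finitely presented.
\end{Rem}

Several ingredients come from elsewhere. Relator graphs built from expanders go back to Gromov \cite{Gro} and Osajda \cite{Os}, and quotients of lamp modules to Austin \cite{Au}. From \cite{OA1} we take the idea of imposing a linear code on each relator graph, one codeword of which marks the graph, and of extending codewords in order of distance. Transporting finitely many homotopies along a lacunary sequence of quotients is the method of \cite{AF}. The averaging arguments in Lemmas \ref{sites} and \ref{random}\,(a) follow those for hyperbolic groups and wreath products in \cite[\S\S\,5.3 and 15.3]{BO}. What we add is an asymptotically exact determination of all reduced norms. It produces a family of non-tempered representations with prescribed topology.

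\section{The proofs}

The group $H$ will be the direct limit of groups $H_n$ satisfying (1). We define a completion $B_n$ of $\bbC H_n$ whose $K$-theory exceeds $K_*(C^*_rH_n)$ by $\widetilde K^*(M)$. The later relations are then chosen so that the reduced norm of $H$ imitates the norm of $B_n$ on a given finite set.

Paths in graphs do not backtrack. We write $\Sigma^{+t}$ for the closed $t$-neighbourhood of a set $\Sigma$, and $b|_W$ for the compression of an operator $b$ to a set $W$ of indices. We use the following localization principle repeatedly.

\begin{Lem}\label{IMS}
Let $b$ be an operator on $\bigoplus_z\mathcal H_z$ with at most $C$ non-zero blocks in each row and column, all of norm at most $C$. Let $\zeta_z\in\ell^2(I)$ be unit vectors with $\|\zeta_z-\zeta_{z'}\|\le\delta$ whenever $b_{zz'}\neq0$. Then $b$ is within $C^2\delta$ of the compression of $\bigoplus_{i\in I}b|_{\{z\,:\,\zeta_z(i)\ne0\}}$ by the isometry $\eta_z\mapsto\eta_z\otimes\zeta_z$.
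\end{Lem}

\begin{proof}
That compression has blocks $\langle\zeta_{z'},\zeta_{z}\rangle b_{zz'}$. Apply Schur's test.
\end{proof}

\subsection{Small cancellation}

Let $q=3^{10^7}$ and $S=\{\sfa,\sfb\}\times\{1,\dots,q\}\times\{0,1\}$. The coordinates of a label are its \emph{direction}, \emph{letter} and \emph{flag}. An edge is \emph{flagged} if its flag is $1$. In \S\,\ref{s-constr} we construct integers $1=L_0<L_1<\cdots$ and finite, possibly disconnected, graphs $\Theta_1,\Theta_2,\dots$ with reduced $S$-labellings. With $c_k=50L_k$ and $N_k=3^{10^6L_k}$, they satisfy\,:
\begin{itemize}
\item[(S1)] $\Theta_k$ has at most $N_k$ vertices and girth at least $2000c_k$;
\item[(S2)] the label of a path of length $L_k$ in $\Theta_k$ is read on no other path of any $\Theta_l$ with $l\ge k$;
\item[(S3)] no path of length $L_k$ in $\Theta_k$ consists of flagged edges.
\end{itemize}
Let $\Gamma_m=\langle S\mid\Theta_1,\dots,\Theta_m\rangle$, identified with its Cayley graph. We recall the following facts of graphical $C'(1/6)$ theory \cite{Ol,Gru,GS}. The group $\Gamma_m$ is torsion-free and hyperbolic. A label-preserving map from a component of $\Theta_k$ to $\Gamma_m$, for $k\le m$, is an isometric embedding with convex image; we call it a \emph{copy of level $k$}. A trivial word bounds a diagram whose faces are simple cycles of copies and whose interior arcs are pieces. A word of length less than $1000c_{n+1}$ that is trivial in $\Gamma_m$ is trivial in $\Gamma_n$, for $n<m$.

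An \emph{admissible tree} in $\Gamma_m$ is a connected subgraph containing no path of length $L_k$ whose label is read in $\Theta_k$, for any $k\le m$. A vertex is an example. For a copy or an admissible tree $Y$, let $\pi_Y(v)$ be the set of points of $Y$ nearest to $v$, and put $d_Y(\Sigma,\Sigma')=\diam\pi_Y(\Sigma\cup\Sigma')$.

\begin{Lem}\label{geom}
Admissible trees are convex trees. Let $Y$ be a copy of level $k$ and $c=c_k$, or an admissible tree in $\Gamma_m$ and $c=c_m$.
\begin{itemize}
\item[(G1)] A geodesic $\gamma$ with no edge in $Y$ has $\diam\pi_Y(\gamma)\le c$.
\item[(G2)] If a geodesic $[v,w]$ meets $Y$ in a path of length $l$, then $d_Y(v,w)$ and $\diam\pi_Y[v,w]$ lie in $[l-2c,l+2c]$. Always $d_Y(v,w)\le d(v,w)+2c$.
\item[(G3)] If $Y$ is a copy, and $Y'$ is another copy or an admissible tree, then $\diam\pi_Y(Y')\le3c$.
\end{itemize}
\end{Lem}

\begin{proof}
Consider a diagram with at most four sides, each geodesic or contained in an admissible tree. Call an arc of a face of level $k$ \emph{short} if its length is less than $L_k$, hence less than $10^{-5}$ times the perimeter. Interior arcs and arcs in an admissible side are short. A geodesic side carries at most half the perimeter of a face.

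In a disc component with several faces, Euler's formula gives $\sum(6-2e-i)\ge6$, where $e$ and $i$ count the exterior and interior arcs of a face. Positive terms come only from faces with $e=1$ whose exterior arc contains a corner. There are at most four such terms, each at most $3$. So $2e+i\le12$ for every face. After cutting at the corners, each face has at most $16$ arcs, each interior or within one side. Hence
\begin{equation}\label{two}
\text{every face has non-short arcs on at least two different sides.}
\end{equation}
In particular, an admissible path and a geodesic with the same ends bound no face. This gives the first claim.

For (G1), take $v,v'\in\gamma$ with nearest points $p,p'\in Y$, and fill the quadrilateral $vv'p'p$. Only the side $[p,p']$ has edges in $Y$. By \eqref{two}, no face lies in $Y$, so the arcs on $[p,p']$ are short and have length less than $c/50$. A face along $[p,p']$ has edges on two of the other three sides. By planarity there is at most one such face for each pair of sides. Thus $d(p,p')\le3\cdot16\cdot c/50$. Statements (G2) and (G3) follow from (G1), convexity and (S2).
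\end{proof}

Since short loops lift, we make the following identifications for $t\le c_{n+1}$ and $m>n$. The $t$-neighbourhood of an admissible tree of $\Gamma_m$ is that of its lift to $\Gamma_n$. The $t$-neighbourhood of a copy $Y$ of level $n+1$ is the quotient, by the deck group, of that of its universal cover, which is an admissible tree in $\Gamma_n$. We write $\Theta_{n+1}^{+t}$ for the disjoint union of these quotients over the components.

\begin{Lem}\label{sites}
Given $\Theta_1,\dots,\Theta_n$ and $r,\delta>0$, there is an $\ell$ with the following property. Let $m\ge n$, with $L_{n+1}\ge3\ell$ if $m>n$, and let $\Sigma\subset\Gamma_m$ be an admissible tree. Call \emph{sites} the vertices, the copies of level $>n$, and $\Sigma$. There are unit vectors $\zeta_v$, $v\in\Gamma_m$, with coordinates indexed by the sites, such that $\|\zeta_v-\zeta_w\|\le\delta$ if $d(v,w)\le r$, and $\zeta_v(i)=0$ if $d(v,i)>\ell$. They depend equivariantly on $\Sigma$, and $\zeta_v(\Sigma)$ depends only on $d(v,\Sigma)$.
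\end{Lem}

\begin{proof}
Let $\Delta$ bound the perimeters of the faces of level $\le n$. Take $j$ large and $\ell=4j$. For a copy $Y$ of level $k>n$, put $Y^\dagger=\{y\in Y:d_Y(\Sigma,y)\ge400c_k\}$. Suppose $Y^\dagger$ comes within $L_{n+1}$ of another copy $Y'$. By Lemma~\ref{geom}, every geodesic from $\Sigma$ to $Y'$ has an edge in $Y$, so $d(\Sigma,Y)<d(\Sigma,Y')$. This cannot hold in both directions. Using also (G3), we see that $\Sigma$ and the sets $Y^\dagger$ are pairwise more than $3\ell$ apart. Let $\Xi$ be their union.

Suppose $d(v,\Xi)\ge3j$, and fix a shortest geodesic $[v,p]$ to $\Sigma$. For $i\le j/4$, let $\Phi(v,i)$ be the set of points $z$ at distance between $j$ and $2j$ from $v'$ on a shortest geodesic $[v',p']$ to $\Sigma$, for some $v'\in v^{+i}$. Fill the quadrilateral $vv'p'p$. A face through $z$ of level $k>n$ would have at least a third of its perimeter on $[v',p']$. Its copy $Y$ would then contain at least $500c_k$ edges of $[z,p']$, so $z\in Y^\dagger$, which is impossible. By \eqref{two}, the point $z$ is therefore within $\Delta$ of $[v,p]$. So $j\le|\Phi(v,i)|\le Cj$, with $C$ depending only on $\Delta$.

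Put $f_v=\sum_{i\le j/8}1_{\Phi(v,i)}$, so that $\|f_v\|_1\ge j^2/8$. If $d(v,w)\le r$, then $\Phi(v,i-r)\subset\Phi(w,i)\subset\Phi(v,i+r)$, whence $\|f_v-f_w\|_1\le2rCj$. Let $\zeta_v$ be $(f_v/\|f_v\|_1)^{1/2}$ if $d(v,\Xi)\ge4j$. Let it be the basis vector of the nearest part of $\Xi$ if $d(v,\Xi)\le3j$. In between, rotate from one to the other linearly in $d(v,\Xi)$.
\end{proof}

\subsection{Lamps}

Fix an integer $d$, to be specified in \S\,\ref{s-model}, and put $\bbA=(\bbF_3^d)^{S^{\pm1}}$. A \emph{pattern} is an $\bbA$-valued function on a subset of $\Gamma_m$. It is a \emph{configuration} if it is defined everywhere.

Along with $\Theta_k$ we construct an integer $R_k>R_{k-1}$ and a vector space $C_k$ of patterns on $\Theta_k^{+R'_k}$, where $R_k'=R_k+D_{k-1}$. Here $R_0=D_0=0$, and $D_k-D_{k-1}$ exceeds the diameter of $Y^{+R_k}$ for all copies $Y$ of level $k$. A pattern is \emph{$n$-legal} if, for every copy $Y$ of level $k\le n$ with $Y^{+R_k}$ in its domain, it agrees on $Y^{+R_k}$ with an element of $C_k$. Let $Z_n$ be the compact group of $n$-legal configurations on $\Gamma_n$. We require\,:
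\begin{itemize}
\item[(S4)] $R_k+2D_{k-1}\le L_k$, and the elements of $C_k$ are $(k-1)$-legal;
\item[(S5)] for every ball $W$ of radius $500c_k$ in $\Theta_k$, lifted to $\Gamma_{k-1}$, each element of $Z_{k-1}$ agrees on $W^{+R'_k}$ with an element of $C_k$.
\end{itemize}

Let $V_n$ be the Pontryagin dual of $Z_n$, and put $H_n=V_n\rtimes\Gamma_n$. Pulling back embeds $Z_{n+1}$ in $Z_n$, which gives surjections $H_n\to H_{n+1}$. Their direct limit is the finitely generated group $H$. The group $\bbZ/2$ acts on everything by $x\mapsto-x$. The norm of $A_n:=C^*_rH_n=C(Z_n)\rtimes_r\Gamma_n$ is the supremum of the norms in the representations $\lambda_x$ on $\ell^2\Gamma_n$, for $x\in Z_n$, where
\begin{equation}\label{reg}
(\lambda_x(f)\eta)(g)=f(g^{-1}x)\eta(g)\,,\qquad(\lambda_x(h)\eta)(g)=\eta(gh)\,.
\end{equation}

\begin{Lem}\label{ext}
Let $m\ge n$ and $\varnothing\ne\Sigma\subset\Gamma_m$.
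\begin{itemize}
\item[(a)] Let $n\ge1$, and call a copy $Y$ of level $n$ \emph{large} if $\diam\pi_Y(\Sigma)>10c_n$. Let $x$ be an $(n-1)$-legal configuration that satisfies the condition of level $n$ on every large copy. Then $x$ agrees on $\Sigma$ with an $n$-legal configuration.
\item[(b)] Suppose $\diam\pi_Y(\Sigma)\le5c_k$ for every copy $Y$ of level $k\le n$ disjoint from $\Sigma$. Then every $n$-legal pattern on $\Sigma^{+(t+D_n)}$ agrees on $\Sigma^{+t}$ with an $n$-legal configuration.
\end{itemize}
\end{Lem}

By Lemma~\ref{geom}, the hypothesis of (b) holds for any subset of an admissible tree. It also holds for the union of an admissible tree, or of a copy of level $>n$, with geodesics starting on it.

\begin{proof}
Statement (b) is trivial for $n=0$. Assume it for $n-1$.

(a) Write $c=c_n$ and fix $o\in\Sigma$. For a copy $Y$ of level $n$ that is not large, put $O_Y=\{v:d_Y(o,v)\le20c\}$. By Lemma~\ref{geom}, this set contains $\Sigma$ and the ball of radius $d(o,Y)$ about $o$. It contains $Y'^{+R_n}$ for every other copy $Y'$ of level $n$ with $d(o,Y')\le d(o,Y)$. It also contains $Y'^{+R_n}$ when $Y'$ is large. Indeed, $Y'$ then meets a geodesic from $o$ to a point of $\Sigma$, and the projection of that geodesic to $Y$ has diameter at most $14c$.

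We correct the copies that are not large, in order of distance from $o$. It suffices to find, for the current $x$, an $(n-1)$-legal configuration $z$ that vanishes on $O_Y$ and such that $x+z$ satisfies the condition on $Y$. Each vertex is then changed only finitely often.

Let $W\subset Y$ be the ball of radius $500c$ about a point of $\pi_Y(o)$. By (S5), some $w\in C_n$ agrees with $x$ on $W^{+R_n'}$. Let $\Sigma_Y$ be the union of $Y$ with the shortest geodesics from points of $O_Y$ to $Y$. The $R'_n$-neighbourhood of those geodesics projects within $23c$ of $\pi_Y(o)$. It is thus more than $D_{n-1}$ away from the support of $w-x$ in $Y^{+R_n'}$. So $w-x$, extended by zero, is an $(n-1)$-legal pattern on $\Sigma_Y^{+R_n'}$. Statement (b) for $n-1$ provides $z$.

(b) By induction, the pattern agrees on $\Sigma^{+(t+D_n-D_{n-1})}$ with an $(n-1)$-legal configuration. The latter satisfies the condition on each copy of level $n$ meeting $\Sigma^{+t}$. On any other such copy, $\Sigma^{+t}$ has projection of diameter at most $7c_n$, by (G1). Apply (a) to $\Sigma^{+t}$.
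\end{proof}

Apply (b) and then (a), first to a vertex and then to a copy. We find that each pattern of $Z_n$ on a ball of radius $L_{n+1}$ occurs in $Z_{n+1}$. We also find that each element of $C_n$, restricted to $Y^{+R_n}$ for one copy $Y$, occurs in $Z_n$. By iteration and compactness,
\begin{equation}\label{persist}
\text{all these patterns occur in }\textstyle\bigcap_mZ_m\,.
\end{equation}

\begin{Lem}\label{locgen}
Given $n$ and $t$, there is a $\rho$ with the following property. For every admissible tree $\tau\subset\Gamma_n$, the restriction of any $x\in Z_n$ to $\tau^{+t}$ is a sum $\sum_{v\in\tau}z_v$, where $z_v$ is an $n$-legal pattern on $\tau^{+t}$ supported in $v^{+\rho}$.
\end{Lem}

\begin{proof}
Root $\tau$, and let $h=2t+4D_n+1$. By Lemma~\ref{ext}\,(b), there is an $x_j\in Z_n$ equal to $x$ within $t$ of the vertices of height $\le jh$, and to $0$ within $t$ of those of height $\ge(j+1)h$. On $\tau^{+t}$ we have $x=x_0+\sum_j(x_{j+1}-x_j)$. The $j$-th difference is supported within $t$ of the heights between $jh$ and $(j+2)h$. Split it according to the ancestor of height $\max(j-1,0)h$. The parts have bounded diameter and are more than $D_n$ apart, so each is legal.
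\end{proof}

For an admissible tree $\tau\ni1$, let $\Sh(\tau,\rho)$ be the set of ends of the geodesics from $1$ whose first $\rho$ edges lie in $\tau$. By (G1), a geodesic from $1$ to $g$ in $\Gamma_n$ leaves $\tau$ within $c_n$ of $\pi_\tau(g)$. With (G2), this gives $\Sh(\tau,\rho+t+4c_n)^{+t}\subset\Sh(\tau,\rho)$.

\begin{Lem}\label{beta}
There are integers $\rho_n$ and linear maps $\beta^n_\tau\colon\bbA\to Z_n$, for the admissible trees $\tau\ni1$ of $\Gamma_n$, with the following properties. The map $\beta_\tau^n$ depends only on $\tau\cap1^{+\rho_n}$. The configuration $\beta^n_\tau(\alpha)$ equals $\alpha$ at $1$, and vanishes on the rest of $\tau$ and on $\Sh(\tau,\rho_n)$. It is supported at $1$ if $n=0$. Finally, $\beta_\tau^{n+1}=\beta^n_\tau$ on $\tau^{+R_{n+1}}$.
\end{Lem}

\begin{proof}
Take $\rho_0=1$. For the inductive step, put $R=R_{n+1}$ and choose $\rho'$, $\rho''$, $\rho_{n+1}$, each sufficiently large in terms of the preceding data. Let $\tau_0=\tau\cap1^{+\rho_{n+1}}$, and let $\alpha$ run through a basis of $\bbA$.

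On $\tau_0^{+(R+D_n)}$, the pattern $\beta^n_{\tau_0}(\alpha)$ is supported in a ball about $1$ whose radius is independent of $\rho'$. Extended by zero, it is thus $n$-legal on the $(R+D_n)$-neighbourhood of $\tau_0\cup\Sh(\tau_0,\rho')$ in $\Gamma_{n+1}$. Lemma~\ref{ext}\,(b) gives an $n$-legal configuration $x$ that agrees with it on $\tau_0^{+R}$ and vanishes on $\Sh(\tau_0,\rho')$.

Now apply Lemma~\ref{ext}\,(a) to $\tau_0^{+R}\cup\Sh(\tau_0,\rho'')$. By Lemma~\ref{geom}, a large copy $Y$ must meet $\Sh(\tau_0,\rho'')$, so $x$ vanishes on $Y^{+R}$. The resulting configuration vanishes on $\Sh(\tau_0,\rho'')$, which contains $(\tau\setminus\tau_0)^{+R}$ and $\Sh(\tau,\rho_{n+1})$.
\end{proof}

Let $\mathcal Y=\bbF_3^d\setminus\{0\}$. Suppose an admissible tree $\tau\subset\Gamma_n$ carries \emph{values} $y_v\in\mathcal Y$ on its vertices. Let $\alpha_v\in\bbA$ have $s$-coordinate $y_v$ if the edge $(v,vs)$ lies in $\tau$, and $0$ otherwise. The \emph{marking} of $\tau$ is
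\begin{equation}\label{mark}
\sum_{v\in\tau}v\cdot\beta^n_{v^{-1}\tau}(\alpha_v)\ \in Z_n\,.
\end{equation}
The term of index $v$ vanishes at $g$ unless $\pi_\tau(g)$ is within $\rho_n+c_n$ of $v$. So the sum is locally finite.

Conversely, let $x$ be any configuration. Call $v$ \emph{valid}, with value $y\in\mathcal Y$, if $x(v)\neq0$, the non-zero coordinates of $x(v)$ all equal $y$, and they involve each of the directions $\sfa^{\pm1},\sfb^{\pm1}$ at most once. Call the edge $(v,vs)$ \emph{marked} if both ends are valid and $x(v)_s\ne0\ne x(vs)_{s^{-1}}$. The marked graph has degree at most $4$. The trees used below have at least one edge and repeat no direction at a vertex. Each is therefore a component of the marked graph of its marking.

\subsection{Random graphs}

Let $F=\langle\sfa,\sfb\rangle$ be free, let $\Omega_0$ be a finite set with a probability $p$, and put $\Omega=\Omega_0^F$. A \emph{local operator} is a self-adjoint matrix $b=\sum_wb_ww$ over the algebraic crossed product of the locally constant functions on $\Omega$ by $F$. For a right $F$-set $\Theta$ and $\omega\in\Omega_0^\Theta$, it defines an operator $b_\omega$ on $\ell^2(\Theta)\otimes\bbC^k$. The reduced norm $\|b\|_r$ is the supremum of the $\|b_\omega\|$ for $\Theta=F$.

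Let $\kappa_p$ be the natural representation on $\bigotimes_F(\ell^2\Omega_0,\sqrt p\,)$. This space is $L^2(\Omega,p^{\otimes F})$, plus sectors in which a finite non-empty set of \emph{defects} takes values outside the support of $p$. It is also the direct sum, over the finite sets $I\subset F$, of the subspaces where exactly the factors in $I$ are \emph{excited}, that is, orthogonal to $\sqrt p$. Let $E_\rho$ be the projection onto the summands with $I\subset1^{+\rho}$.

Now let $\Theta$ be the $F$-set given by two independent uniform permutations of $N$ points. We write ``whp'' for ``with probability tending to $1$ as $N\to\infty$''. Let $\Theta^\circ$ be the set of $v$ such that $w\mapsto vw$ is injective on the ball of radius $(\log\log N)^2$. Whp it misses only $o(N)$ points. We use the theorem of Bordenave and Collins \cite{BC}\,: the norm of a fixed matrix over $\bbC F$ on $\ell^2(\Theta)\ominus\bbC1$ converges in probability to its norm in the regular representation $\lambda$.

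\begin{Lem}\label{random}
Let $b$ be a local operator and let $\eps>0$.
\begin{itemize}
\item[(a)] For large $\rho$ and all $p$, we have $\|(1-E_\rho)\kappa_p(b)(1-E_\rho)\|\le\|b\|_r+\eps$.
\item[(b)] If $\omega\in\Omega_0^\Theta$ is i.i.d.\ of law $p$, then whp $\|b_\omega|_{\Theta^\circ}\|\le\max(\|b\|_r,\|\kappa_p(b)\|)+\eps$.
\end{itemize}
\end{Lem}

\begin{proof}
Let $r$ bound the lengths of the words in $b$ and the radius on which the $b_w$ depend. Choose $\theta>0$ small, and then $\rho$ large.

(a) For $I\not\subset1^{+\rho}$, let $\zeta_I\in\ell^2F$ be the normalization of $(e^{\theta|w|})_{w\in I}$. Each term of $b$ translates $I$ by at most $r$, and otherwise alters only boundedly many points near $1$. The translation changes the weights by factors within $e^{\pm\theta r}$, and the altered points have negligible relative weight. As in Lemma~\ref{IMS}, the operator is within $\eps$ of a compression of $(\kappa_p\otimes\lambda)(b)$. The latter has norm at most $\|b\|_r$, by Fell's absorption principle.

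(b) Let $\mathbf b$ be the direct sum of the $b_\omega|_{\Theta^\circ}$, acting on $\ell^2(\Theta^\circ)\otimes\bbC^k\otimes\bigotimes_\Theta\ell^2\Omega_0$. Decompose this space according to the pairs $(v,I)$, with $I\subset\Theta$ the excited set. A non-zero block of $\mathbf b$ moves $v$ by at most $r$ and alters $I$ only inside $v^{+r}$. Put $j=\lceil\log^2N\rceil$, and let $\mathbf b'$ be the compression of $\mathbf b$ to $|I|\le2\cdot3^rj$. Applying $\mathbf b^j$ to the vectors with $I=\varnothing$ gives
$$
\mathbb E_\omega\operatorname{tr}(b_\omega|_{\Theta^\circ})^{2j}\le kN\|\mathbf b'\|^{2j}.
$$
By Markov's inequality, it is enough to bound $\|\mathbf b'\|$.

Give the point $\infty$ the weight $e^{-\theta\rho/2}$, and each $i\in I$ the weight $e^{-\theta|d(v,i)-\rho|}$. Normalize in $\ell^2(\Theta\sqcup\{\infty\})$. This vector changes little along a non-zero block, because the points of $v^{+r}$ have weight at most $e^{-\theta(\rho-2r)}$. Discard the points $i$ with $d(v,i)>\frac14(\log\log N)^2$. Discard $\infty$ if some $i\in I$ has $|d(v,i)-\rho|\le\rho/4$. The relative weight lost is small, since $|I|=O(\log^2N)$. Renormalize and apply Lemma~\ref{IMS}.

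For an index $i\in\Theta$, the point $v$ is confined to a ball that lifts to $F$. The compression then has norm at most $\|b\|_r$. For the index $\infty$, the set $I$ splits into a part within $3\rho/4$ of $v$ and a part beyond $5\rho/4$. The blocks leave the far part and its tensor factors unchanged. Once these are fixed, we get a compression of
$$
\hat b=\sum_wE_\rho\kappa_p(b_ww)E_\rho\otimes w\,,
$$
a fixed matrix over $\bbC F$, acting on $\ell^2\Theta$. In the trivial representation, $\hat b$ is a compression of $\kappa_p(b)$. In the regular one, it is a compression of $(\kappa_p\otimes\lambda)(b)$. We conclude by \cite{BC}.
\end{proof}

\begin{Lem}\label{stable}
Given $C,r,\eps$, there is an $\eta>0$ such that $\Theta$ has the following property whp. Let $\Theta'$ be a subgraph of girth at least $1/\eta$. Let $b$ be an operator on $\ell^2(\Theta')\otimes\bbC^k$ whose blocks have norm at most $C$ and vanish at distance $>r$. For a subtree of $\Theta'$, keep only the blocks between vertices joined in it by a path of length $\le r$. Suppose that the resulting operators all have norm at most $\gamma$. Then, for every set $W$ of at most $\eta N$ vertices,
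$$
\|b\|\le\max(\gamma,\|b|_{\Theta'\setminus W}\|)+\eps\,.
$$
\end{Lem}

\begin{proof}
Apply Lemma~\ref{IMS} with two indices and a slowly varying function of the distance to $W$. It remains to bound $b|_{W^{+j}}$, where $j$ depends only on $C,r,\eps$.

Fix a small $\delta>0$. The probability that some set of $i\le\eta'N$ vertices spans more than $(1+\delta)i$ edges is at most $\sum_i\binom Ni4^i(i/N)^{(1+\delta)i}$. This tends to $0$ if $\eta'$ is small. So, for small $\eta$ and by the girth assumption, every set of $i\ge1$ vertices of $W^{+(j+r)}$ spans at most $(1+2\delta)(i-1)$ edges of $\Theta'$. By Edmonds' description of the forest polytope \cite{Ed}, the graph spanned by $W^{+(j+r)}$ has a random subforest containing each edge with probability $1/(1+2\delta)$. The operators attached to these forests have norm at most $\gamma$. On $W^{+j}$, their mean is within $O(\delta)$ of $b$.
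\end{proof}

\subsection{The completions $B_n$}\label{s-model}

Choose $d$ so large that the orbits of vertices of $M$ can be assigned distinct pairs $\{\pm y\}\subset\mathcal Y$. Send a free orbit to $\delta_y,\delta_{-y}$, and a fixed vertex to their average. This embeds $M$ equivariantly in the simplex of probability measures on $\mathcal Y$. Let $P=M\cup[0,1]$, with $1$ glued to $*$ and the interval fixed by the involution. Put $P^\circ=P\setminus\{0\}$.

Let $\Omega_0=\{1,\dots,q\}\times\{1,\dots,q,\varnothing\}\times\mathcal Y$. At each vertex of an $F$-set, $\omega$ specifies the letter of the outgoing $\sfa$-edge, the letter or the absence of the outgoing $\sfb$-edge, and a value. For $u\in P$, define a law $p_u$ with independent coordinates and uniform letters, as follows. If $u\in M$, the $\sfb$-edge is present and the value has law $u$. If $u\in[0,1]$, the $\sfb$-edge is present with probability $u$ and the value has law $*$.

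A path of present edges is \emph{suspect of level $k$} if it has length $L_k$ and its label, flags being ignored, is read in $\Theta_k$. At \emph{stage $n$}, we flag exactly the edges on suspect paths of level $\le n$. For $\omega\in\Omega$, the \emph{cluster} is the component of $1$ in the graph of present edges of $F$. By (S3), it maps onto an admissible tree $\tau_\omega\ni1$ in $\Gamma_n$. Let $x_\omega$ be the marking \eqref{mark} of $\tau_\omega$. The configuration $x_\omega$ and the cluster, with its letters and values, determine each other.

Let $\mathcal E$ be $\Omega\times\Gamma_n$ modulo change of root. That is, if $w$ in the cluster maps to $v\in\tau_\omega$, then $(\omega,vg)$ is identified with $(w^{-1}\omega,g)$. The \emph{gate} of $g$ is the $v\in\tau_\omega$ for which $v^{-1}g$ is least in the shortlex order. The pairs with gate $1$ form a fundamental domain. They cut out a subspace $\mathcal H_u$ of $\bigotimes_F(\ell^2\Omega_0,\sqrt{p_u}\,)\otimes\ell^2\Gamma_n$, which is an $L^2$-space on $\mathcal E$. Formulas \eqref{reg}, with $x=x_\omega$, define a representation $\sigma_u$ of $H_n$ on $\mathcal H_u$. Rotating $\sqrt{p_u}$ continuously to a fixed vector shows that the $\sigma_u$ form a continuous, $\bbZ/2$-equivariant field over $P$.

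For a self-adjoint matrix $a$ over $\bbC H_n$, the compression of $\sigma_u(a)$ to $|g|\le\ell$ is $\kappa_{p_u}(a^\ell)$ for a local operator $a^\ell$. Each $(a^\ell)_\omega$ is a direct sum, over the clusters, of compressions of operators $\lambda_x(a)$. So $\|a^\ell\|_r\le\|a\|_{A_n}$.

Let $B_n$ be the completion of $\bbC H_n$ for the norm
$$
\|a\|_{B_n}=\max\Big(\|a\|_{A_n},\ \sup_{u\in P}\|\sigma_u(a)\|\Big)\,,
$$
and let $J_n$ be the kernel of $B_n\to A_n$. A representation is \emph{tempered} if it factors through $A_n$. A cyclic representation is tempered as soon as its vector functional is bounded for $\|\cdot\|_{A_n}$. Let $\xi\in\mathcal H_u$ be the unexcited unit vector at $g=1$, and let $\mathcal K_u$ be the cyclic subspace it generates.

\begin{Prop}\label{ideal}
The ideal $J_n$ is the algebra of compact operators on the Hilbert $C_0(P^\circ)$-module with fibres $\mathcal K_u$.
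\end{Prop}

\begin{proof}
\emph{Compactness.} Apply Lemmas \ref{IMS} and \ref{sites} on $\mathcal E$, with $m=n$ and $\Sigma=\tau_\omega$. The vertex sites contribute direct integrals of compressions of the $\lambda_{x_\omega}(a)$. The site $\Sigma$ contributes $\kappa_{p_u}(a^\ell)$. Let $E$ be $E_\rho$ restricted to $|g|\le\ell$, with $\rho$ large. It is a continuous field of projections of finite rank, and it commutes with multiplication by $\zeta(\Sigma)$. Lemma~\ref{random}\,(a) gives
$$
\|(1-E)\sigma_u(a)(1-E)\|\le\|a\|_{A_n}+\eps\qquad(u\in P)\,.
$$
Approximating an element of $J_n$ by such an $a$, we see that $J_n$ acts by continuous fields of compact operators.

\emph{The complement of $\mathcal K_u$ is tempered.} It is generated by vectors $\eta$ at $g=1$ of two kinds\,: those with a prescribed non-empty set of defects, and locally constant functions with zero conditional expectation given the cluster. Indeed, given the cluster, the variables off it are independent, and this conditional expectation preserves locally constant functions. In both cases $\langle\sigma_u(fg)\eta,\eta\rangle=0$ for all $g$ outside a finite set independent of $f$. The functional is therefore bounded for $\|\cdot\|_{A_n}$.

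\emph{The space $\mathcal K_u$ is tempered only for $u=0$.} For $u=0$ the cluster is a line. The state of $\xi$ is then a limit of averages of vector states of the $\lambda_{x_\omega}$, given by long intervals in that line.

Let $u\ne0$. In any configuration, discard the marked edges that lie on a marked path of length $L_k$ read in $\Theta_k$, for some $k\le n$. What remains is a forest, by Lemma~\ref{geom}. Join two of its vertices $v,w$ of degree $\ge3$ if they bound a segment of length $\le j$ whose inner vertices have degree $2$. Give this edge the weight $(\deg v\deg w)^{-1/2}$. The resulting adjacency operator $T_j$ belongs to $\bbC H_n$. Root each component, and for a child $v$ of $w$ use
$$
\frac{2|\eta(v)\eta(w)|}{\sqrt{\deg v\deg w}}\le\frac{\sqrt2\,|\eta(v)|^2}{\deg v}+\frac{|\eta(w)|^2}{\sqrt2\,\deg w}\,.
$$
This gives $\|T_j\|_{A_n}\le2\sqrt2/3<1$. In $\mathcal K_u$, however, consider the non-zero vector $\sqrt{\deg}\;1_{\deg\ge3}$ at $g=1$. Its Rayleigh quotient for $T_j$ tends to $1$, because the segments are almost surely finite.

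\emph{The $\mathcal K_u$ are irreducible and pairwise inequivalent.} Suppose that $g\notin\tau_\omega$, and that its marked component in $x_\omega$ is an admissible tree $\tau'$. Then $\tau'$ is disjoint from $\tau_\omega$, so it has bounded projection by (G1). Only finitely many terms of \eqref{mark} are non-zero on $\tau'^{+1}$. Hence $g^{-1}\tau'$, with its values, belongs to a fixed countable set $\mathcal N$.

Let $Z(u)$ be the Borel set of configurations whose marked component at $1$ is an admissible tree outside $\mathcal N$ with empirical law $p_u$ along its $\sfa$-line. The law of the cluster has no atoms. So the indicator of $Z(u)$ acts on $\mathcal K_{u'}$ as zero if $u'\ne u$, and as the projection onto $g=1$ if $u'=u$. This proves inequivalence. The range of that projection is cyclic, and it is the $L^2$-space of the cluster. On it, $C(Z_n)$ generates all multiplication operators, and the step along the marked $\sfa$-edge is ergodic. So the commutant is trivial.

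Thus $J_n$ lies in the stated algebra. The irreducible representations of the latter remain irreducible and inequivalent on $J_n$. The Stone-Weierstrass theorem for type I algebras \cite[\S\,11.1]{Di} gives equality.
\end{proof}

Define $\iota_n\colon C_0(M\setminus*)\to J_n$ by letting $\phi$ act as $\phi(u)$ times the projection onto $\xi$. Let $\Lambda$ be $1$ or $\bbZ/2$. The interval $(0,1]$ has trivial equivariant $K$-theory. So $\iota_n$ induces an isomorphism $\widetilde K_\Lambda^*(M)\cong K_*(J_n\rtimes\Lambda)$.

The group $H_n\rtimes\Lambda$ satisfies (1). Indeed, hyperbolic groups satisfy the conjecture with coefficients \cite{La}, and this property passes to extensions with amenable kernel \cite{CE}. The assembly map factors through the maximal $C^*$-algebra, hence through $B_n\rtimes\Lambda$. The six-term sequence therefore splits\,:
\begin{equation}\label{split}
K_*(B_n\rtimes\Lambda)=\Ktop_*(H_n\rtimes\Lambda)\oplus\widetilde K^*_\Lambda(M)\,.
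\end{equation}

\subsection{The inductive construction}\label{s-constr}

Suppose the first $n$ levels have been built, so that $B_n$ is defined. We may then name a finite set $\mathcal F_n$ of self-adjoint matrices over $\bbC H_0$, a number $\eps_n>0$, and one more self-adjoint matrix $e_n$. Let $\ell_n$ be given by Lemma~\ref{sites}, so that the error in Lemma~\ref{IMS} is at most $\eps_n$ on $\mathcal F_n$.

\begin{Prop}\label{step}
Level $n+1$ can be chosen to satisfy {\rm(S1)--(S5)} and the following. The space $C_{n+1}$ contains a pattern $w_0$ that lifts to a marking \eqref{mark} on the universal cover of each component. For $j\le n$, $a\in\mathcal F_j$ and $w\in C_{n+1}$,
\begin{equation}\label{local}
\big\|\lambda_w(a)|_{\Theta_{n+1}^{+\ell_j}}\big\|\le2\eps_j+
\begin{cases}\|a\|_{B_j}&\text{if }w=\pm w_0\,,\\ \|a\|_{A_j}&\text{otherwise.}\end{cases}
\end{equation}
If all levels are chosen in this way, then for $a\in\mathcal F_n$ and $m>n$,
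\begin{equation}\label{updown}
\|a\|_{A_m},\ \|a\|_{C^*_rH}\le\|a\|_{B_n}+3\eps_n\,,\qquad
\|e_n\|_{C^*_rH}\ge\|e_n\|_{B_n}-\tfrac1{n+1}\,.
\end{equation}
\end{Prop}

\begin{proof}
\emph{Order of the choices.} Let $\eta_n$ be given by Lemma~\ref{stable} for $\eps_n$ and for the propagation and block bounds of the $a^{\ell_n}$, $a\in\mathcal F_n$. The norm $\|e_n\|_{B_n}$ is attained to within $1/(2n+2)$ by a test vector of one of two kinds. The first is finitely supported in some $\lambda_x$. The second is locally constant, without defects and with $|g|$ bounded, in some $\sigma_u$. Fix this $u$, or any $u$ in the first case.

Take $R_{n+1}$ so large that the test vector and the compressions to $\tau^{+\ell_n}$ involve only lamps within $R_{n+1}$ of the root or of the tree. Then let $L=L_{n+1}$ and $N=N_{n+1}$ tend to infinity. Besides (S4) and $L\ge3\ell_n$, we require that $3^{-L}$ be much smaller than $\eta_n$ divided by the size of the balls on which the $a^{\ell_n}$ depend.

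\emph{The graph.} Take the random $F$-set $\Theta$, with $\omega$ i.i.d.\ of law $p_u$ and with the flags of stage $n$. Remove the absent edges. Delete the vertices on cycles of length less than $10^5L$, and those on entirely flagged paths of length $L$. The result is $\Theta_{n+1}$, and it satisfies (S1) and (S3).

Whp only $o(N)$ vertices are deleted. For the short cycles, the expected number is $O(N^{1/10})$. For the flagged paths we may compute in the tree $F$. A given path of length $L_k$ is suspect with probability at most $N_kq^{-L_k}=\vartheta^{L_k}$, where $\vartheta=3^{-9\cdot10^6}$. Suppose a path $\gamma$ of length $L$ is entirely flagged. Select greedily, longest first, edge-disjoint suspect paths $\gamma_i$ sharing an edge with $\gamma$. Then $5\sum|\gamma_i|\ge L$. By independence, the probability of this event is at most
$$
\vartheta^{L/10}\prod_{e\in\gamma}\Big(1+\sum_{\gamma'\ni e}\vartheta^{|\gamma'|/2}\Big)\le(2\vartheta^{1/10})^L.
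$$
This beats the number of paths of length $L$ through a vertex.

Condition (S2) holds for $k\le n$ and $l=n+1$, because suspect paths are entirely flagged and (S3) holds for $\Theta_k$. For $k=n+1$, there are at most $4\cdot3^LN^2$ pairs of distinct paths of length $L$ with the same directions. Equality of their letters imposes at least $L/2$ independent conditions, so it has probability at most $q^{-L/2}=N^{-5}$. Thus (S2) holds whp.

\emph{The code.} The universal covers of the components are admissible trees in $\Gamma_n$. Their markings, with the values given by $\omega$, descend to $w_0$.

Next apply Lemma~\ref{locgen} with $t=R'_{n+1}+D_n$. At each vertex $v$, choose independently a uniformly random legal pattern supported in $v^{+\rho}$. Add these, and restrict to $\Theta_{n+1}^{+R'_{n+1}}$. The space of choices at $v$ depends only on the shape of a bounded ball about $v$. So the choices can be encoded by i.i.d.\ uniform variables in one finite vector space, namely the product of these spaces over all shapes. Performed on an admissible tree $\tau$, this procedure gives a Haar-distributed element of the restriction of $Z_n$ to $\tau^{+R'_{n+1}}$, by Lemmas \ref{ext}\,(b) and \ref{locgen}.

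Let $C_{n+1}$ be spanned by $w_0$ and $\lceil\sqrt N\rceil$ independent such patterns $w_i$. In (S5) there are at most $N$ balls, and the spaces to be spanned have dimension $O(N^{1/40})$. So (S5) holds whp.

\emph{Proof of \eqref{local}.} Fix $j$, $a$ and the coefficients of $w=\sum t_iw_i$. Using gates, regard the left side of \eqref{local} as the norm of an operator $b'$ on $\ell^2(\Theta_{n+1})\otimes\bbC^k$. On a subtree, $b'$ is a compression of some $\lambda_x(a)$ with $x\in Z_j$. So Lemma~\ref{stable} applies with $\gamma=\|a\|_{A_j}$.

Suppose first that $w=w_0$. By Lemma~\ref{beta}, the operator $b'$ agrees with the operator $(a^{\ell_j})_\omega$ of stage $j$, except near deleted vertices and near edges whose flags at stages $j$ and $n$ differ. An edge is of the latter kind with probability at most $3^{-L_{j+1}}$. So whp there are at most $\eta_jN/2$ exceptional vertices. Since $\|\kappa_{p_u}(a^{\ell_j})\|\le\|a\|_{B_j}$, Lemmas \ref{random}\,(b) and \ref{stable} give \eqref{local}. The case $w=-w_0$ is the same, with $-u$ in place of $u$.

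In the other cases, either $w=0$ or some $t_i$ with $i\ge1$ is non-zero. Off $o(N)$ vertices, $b'$ then equals $b_{\omega'}$. Here $\omega'$ is i.i.d.; it consists of $\omega$ and the linear combination of the variables encoding the $w_i$. The local operator $b$ is one of finitely many, independent of $N$, and $\|b\|_r\le\|a\|_{A_j}$. We claim that its Koopman norm is also at most $\|a\|_{A_j}$.

To see this, work on the infinite cluster $\tau$. Extend the pattern to a uniformly random $x\in Z_n$, or take $x=0$ if $w=0$. The law $\nu$ of $x$ is invariant and \emph{independent of $\tau$}. Pull $x$ back to $\Gamma_j$, and build a representation $\sigma$ of $H_j$ as in \S\,\ref{s-model}, with $(\omega',x)$ in place of $\omega$. The Koopman image of $b$ is a compression of $\sigma(a)$. The bounded functions $\eta$ at $g=1$ generate $\sigma$, and
$$
\Big|\Big\langle\sigma\Big(\sum f_gg\Big)\eta,\eta\Big\rangle\Big|\le\|\eta\|_\infty^2\sum_g\Pr(g\in\tau)\,\|f_g\|_{L^2(\nu)}\,.
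$$
By convexity, $\Pr(g\in\tau)\le q^{-|g|}$. Hence $\sum_g\Pr(g\in\tau)^2\le\sum_i4\cdot3^iq^{-i}<\infty$. Moreover $\sum_g\|f_g\|^2_{L^2(\nu)}\le\|\sum f_gg\|^2_{A_j}$. So $\sigma$ is tempered, and the claim follows.

By Lemma~\ref{random}\,(b), whp $\Theta$ is such that the set of $\omega''$ with $\|b_{\omega''}|_{\Theta^\circ}\|\le\|a\|_{A_j}+\eps_j$ has probability at least $1/2$. By concentration in product spaces, $\omega'$ is within Hamming distance $N^{0.9}$ of this set, except with probability at most $\exp(-N^{0.7})$. This holds simultaneously, whp, for all of the at most $3^{\sqrt N+2}$ coefficient vectors. Then $b'$ agrees with such a $b_{\omega''}$ off $o(N)$ vertices, and Lemma~\ref{stable} gives \eqref{local}.

\emph{Proof of \eqref{updown}.} Apply Lemmas \ref{IMS} and \ref{sites} to $\lambda_x(a)$, for $x\in Z_m$, with $\Sigma$ a vertex. Balls of radius $\ell_n$ lift to $\Gamma_n$ and contribute at most $\|a\|_{A_n}$. Copies of level $>n$ are handled by \eqref{local}. This bounds $\|a\|_{A_m}$. Testing on finitely supported vectors gives $\|a\|_{C^*_rH}\le\liminf_m\|a\|_{A_m}$.

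For $e_n$, a test vector of the first kind transfers to $H$ by \eqref{persist}. A test vector of the second kind can be evaluated at each vertex of $\Theta_{n+1}$. By the law of large numbers, the Rayleigh quotient of the resulting vector for $\lambda_{w_0}(e_n)$ converges in probability to that in $\sigma_u$. Some component does at least as well, and it transfers to $H$ by \eqref{persist}.
\end{proof}

\subsection{$K$-theory}

Regard a matrix over $\bbC[H_0\rtimes\bbZ/2]$ as a matrix of twice the size over $\bbC H_0$. This is isometric for all our completions. A $K$-theory class of a completion is represented by an almost projection or an almost unitary over the group ring, with algebraic coefficients. An equality of such classes is witnessed by a finite chain of these matrices, consecutive ones being close.

Either fact thus follows from finitely many strict norm inequalities. These merge into a single inequality $\|e\|<1$ with $e$ self-adjoint, which we call a \emph{certificate}. It proves the same fact in every completion in which it holds.

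\PrfOf{Theorem \ref{realize}}
Let $(e_n)$ list all self-adjoint matrices with algebraic coefficients, each infinitely often. By \eqref{updown}, we have two transfer principles\,:
\begin{itemize}
\item[(T1)] a certificate valid in $C^*_rH$ is valid in $B_n$ for infinitely many $n$;
\item[(T2)] finitely many certificates valid in $B_n$ hold in $C^*_rH$ and in all $A_m$, $m>n$, if we put them in $\mathcal F_n$ and take $\eps_n$ small.
\end{itemize}
We treat $\Lambda=1$ and $\Lambda=\bbZ/2$ simultaneously.

\emph{The choice of $\mathcal F_0$.} Let $T\in\bbC H_0$ be the adjacency operator of the marked graph. Let $1_y$ be the indicator that the root is valid with value $y$. Let $\mathcal T$ be the non-unital algebra they generate. We claim that its closure in $B_0$ contains the image of $\iota_0$.

Choose a continuous function $h$ on $[-4,4]$ that vanishes on $[-4,2\sqrt3]$, with $h(4)=1$. Forests of degree at most $4$ have norm at most $2\sqrt3$. So $h(T)=0$ in $A_0$. In $\sigma_u$, it vanishes off $g=1$, where the lamps are zero. At $g=1$, it vanishes on the vectors with an excited value, since there $T$ is a direct integral of adjacency operators of trees. For $u\in M$ the same applies to all excitations, and $h(T)$ is the projection onto $\xi$. It follows that
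$$
h(T)\big(1_y-*(y)\big)h(T)=\iota_0\big(u\mapsto u(y)-*(y)\big)\,.
$$
These functions generate $C_0(M\setminus*)$, which proves the claim.

Choose finitely many generators $z_i$ of $\widetilde K^*_\Lambda(M)$. Represent them by projections or unitaries $s_i+Q_i$, with $s_i$ a scalar matrix and $Q_i$ a matrix over $C_0(M\setminus*)\rtimes\Lambda$. Choose matrices $a_i$ over $\mathcal T\rtimes\Lambda$, with algebraic coefficients and self-adjoint in even degree, within $10^{-3}$ of $\iota_0Q_i$. In particular $\|a_i\|_{A_0}<10^{-3}$. Write $[a_i]$ for the class of $s_i+a_i$ minus that of $s_i$.

Put in $\mathcal F_0$ the self-adjoint dilations of the $a_i$. Add certificates that the $[a_i]$ are defined, and that they satisfy a finite generating set of the relations among the $z_i$. Take $\eps_0\le10^{-3}$ and small enough for (T2). Then $z_i\mapsto[a_i]$ defines a homomorphism
$$
\psi\colon\quad\widetilde K^*_\Lambda(M)\longrightarrow\coker\mu_*^{H\rtimes\Lambda}.
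$$

\emph{For every $m\ge1$, the class $[a_i]$ is defined in $B_m\rtimes\Lambda$, and its second component in \eqref{split} is $z_i$.} Let $f\in\bbC H_m$ be the indicator that the root is valid and that its marked component has at most $N_m$ vertices. It commutes with $\mathcal T\rtimes\Lambda$. We first show that
\begin{equation}\label{close}
\|(1-f)a_i-\iota_mQ_i\|_{B_m}\le4\cdot10^{-3}.
\end{equation}
In $A_m$, apply Lemmas \ref{IMS} and \ref{sites} with $n=0$ to $(1-f)a_i$. Balls, and copies not carrying $\pm w_0$, contribute at most $\|a_i\|_{A_0}+2\eps_0$, by \eqref{local}. A copy $Y$ carrying $\pm w_0$ contributes nothing. Indeed, $f=1$ on its valid vertices, and the lamps vanish on $Y^{+R_1}\setminus Y$ by Lemma~\ref{beta}.

In $\sigma_u$, the subspace $g=1$ is invariant under $\mathcal T$. There $f=0$, and the actions of $\mathcal T$ and $\iota_m$ do not depend on $m$. So the difference in \eqref{close} has norm at most $10^{-3}$ on it. On the orthogonal complement, argue as in $A_m$, with $\Sigma=\tau_\omega$. The site $\Sigma$ contributes nothing, as the lamps vanish on $\tau_\omega^{+R_1}\setminus\tau_\omega$. This proves \eqref{close}, so $[(1-f)a_i]=\iota_{m*}z_i$.

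Next, $f\mathcal T$ lies in a finite-dimensional subalgebra of $\bbC H_m$. This subalgebra has one matrix summand for each translation class of marked components, with their values, of size at most $N_m$. Since $\Gamma_m$ is torsion-free, the diagonal matrix units lie in $\bbC V_m$, and $\bbZ/2$ permutes the summands freely. By (T2), the class $[fa_i]$ is defined in $A_m\rtimes\Lambda$, hence in the crossed product of this subalgebra by $\Lambda$. It is therefore a combination of projections coming from finite subgroups of $V_m$. So it lies in the first summand of \eqref{split}. As $[a_i]=[fa_i]+[(1-f)a_i]$, the assertion follows.

\emph{The choice of $\mathcal F_n$ for $n\ge1$.} Enumerate the matrices over $\bbC[H_0\rtimes\Lambda]$ with algebraic coefficients. Consider those among the first $n$ that define a class in $B_n\rtimes\Lambda$. By the last step, each such class is the sum of a combination of the $[a_i]$ and a class from $\Ktop_*(H_n\rtimes\Lambda)$. Represent the latter in the maximal $C^*$-algebra of $H_n\rtimes\Lambda$. Put certificates of these equalities in $\mathcal F_n$. This completes the construction of $H$.

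\emph{Conclusion.} The functor $\Ktop_*$ commutes with our direct limit, because finite subgroups and the conjugations between them lift to a finite stage; compare \cite{BEL}. Suppose that $\mu(x)=\sum n_i[a_i]$ in $K_*(C^*_r(H\rtimes\Lambda))$, and lift $x$ to some stage $j$. By (T1), the same equality holds in $B_m\rtimes\Lambda$ for some $m>j$. Then \eqref{split} gives $\sum n_iz_i=0$, so $\psi$ is injective. Taking all $n_i=0$, it also shows that $x$ dies at stage $m$. So $\mu$ is injective.

Finally, take a matrix representing a class of $C^*_r(H\rtimes\Lambda)$. By (T1), it defines a class in $B_n\rtimes\Lambda$ for some $n$ beyond its place in the enumeration. By the choice of $\mathcal F_n$ and (T2), its class is a combination of the $[a_i]$ modulo the image of $\mu$. So $\psi$ is surjective.
\qed

\PrfOf{Theorem \ref{any}}
Apply Theorem~\ref{realize} to a wedge of spheres and Moore spaces, with the trivial involution.
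\qed

\PrfOf{the Main Theorem}
For a given discrete group, (1) and (2) are equivalent \cite{BK,Sc}. The translation into codescent is \cite[Thms.~1.1 and~1.2]{BM}. It remains to choose $M$ in Theorem~\ref{realize}.

For (i), let $M$ be the unit disc with its boundary identified by $z\mapsto z^3$, with complex conjugation as involution. Then $\widetilde K^0(M)=\bbZ/3$ and $\widetilde K^1(M)=0$. The fixed set is the arc $[-1,1]$. The quotient of its complement consists of one open $1$-cell and one open $2$-cell. The attaching map runs over the $1$-cell three times, in alternating directions, so it has degree $\pm1$. Hence $\widetilde K^*_{\bbZ/2}(M)=0$.

For (ii), recall Jones' theorem \cite{Jo}\,: every finite $\bbF_2$-acyclic complex is the fixed set of an involution on a finite contractible complex. Let $M$ be such a complex whose fixed set is the mod $3$ Moore space just used. Then $\widetilde K^*(M)=0$. By the localization theorem, $\widetilde K^0_{\bbZ/2}(M)[1/2]$ contains $\widetilde K^0(M^{\bbZ/2})[1/2]=\bbZ/3$ as a direct summand.
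\qed

\end{document}
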